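\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\sD{\mathcal{D}}
\def\sE{\mathcal{E}}
\def\sF{\mathcal{F}}
\def\sN{\mathcal{N}}
\def\sW{\mathcal{W}}
\def\sX{\mathcal{X}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\bB{\mathbb{B}}
\def\bE{\mathbb{E}}
\def\bP{\mathbb{P}}
\def\1{\mathbf{1}}
\def\eps{\varepsilon}
\def\diam{\operatorname{diam}}
\def\dist{\operatorname{dist}}
\def\osc{\operatorname{osc}}
\def\dv{\operatorname{div}}
\def\Lip{\operatorname{Lip}}

\numberwithin{equation}{section}

\begin{document}

\title{Stable-like jump processes as traces of Euclidean diffusions}
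\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider symmetric pure jump processes with two-sided mixed stable-like heat kernel estimates on doubling metric measure spaces. The order of the process may be two or larger, and the space need not carry a diffusion. We first embed the space quasisymmetrically in a Euclidean space, so that the Dirichlet form becomes comparable to a classical stable-like form of order $\alpha<2$. We then show that, up to a bounded perturbation of its jump kernel, the process is the trace on the embedded set of a Euclidean diffusion with Gaussian heat kernel estimates, generated by $w^{-1}\dv(w\nabla)$ for a Muckenhoupt $A_1$ weight $w$. We obtain a geometric criterion for a space to carry a stable-like process with a given scale function, and show that the set of admissible orders is always open.
\end{abstract}

\maketitle

\section{Introduction}\label{S:1}

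The rotationally symmetric $\alpha$-stable process on $\R^n$ is the trace on the hyperplane $\{t=0\}$ of the diffusion in $\R^{n+1}$ associated with $\dv(|t|^{1-\alpha}\nabla)$; see \cite{MO,CS}. Much more generally, a reflected diffusion with sub-Gaussian heat kernel bounds on a uniform domain leaves on the boundary a jump process with stable-like heat kernel bounds, provided a capacity density condition holds \cite{KM2,CC2}.

The purpose of this paper is to prove a converse. Up to a bounded perturbation of the jump kernel, \emph{every} stable-like jump process is the trace of a diffusion, and Euclidean diffusions with Gaussian heat kernel bounds suffice to produce all of them.

Chen and Kumagai \cite{CK} proved that on a $d$-set in $\R^n$, a jump kernel comparable to $|x-y|^{-d-\alpha}$ with $0<\alpha<2$ leads to the estimate
\[
p(t,x,y)\asymp t^{-d/\alpha}\wedge\frac{t}{|x-y|^{d+\alpha}},\qquad 0<t<1.
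\]
The restriction $\alpha<2$ makes Lipschitz functions available as cut-off functions. On Sierpinski gaskets and carpets, subordination of Brownian motion gives stable-like processes of every order below the walk dimension, which exceeds $2$, and Lipschitz cut-off functions can no longer be used. On a general doubling space $(\sX,d,m)$, the estimates ${\bf HK}(\phi)$, with a scale function $\phi(r)$ in place of $r^\alpha$, were characterized in \cite{CKW,Ma} by a two-sided bound ${\bf J}_\phi$ on the jump kernel together with a cut-off Sobolev inequality; see also \cite{GHH}. Cao and Chen \cite{CC1} showed that this inequality, and hence ${\bf HK}(\phi)$, passes to the reflected process on any Ahlfors regular open subset. This gives many processes of order at least $2$ that do not come with an underlying diffusion. Murugan \cite{Mu}, building on Eriksson-Bique \cite{E}, reduced the cut-off Sobolev inequality to a capacity bound ${\rm Cap}(\phi)_\leq$.

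These conditions postulate the existence of good functions. They do not say which geometry produces such functions, or how the processes of order at least $2$ are related to the classical ones. We answer both questions by means of the following notion. Here $V(x,r):=m(B(x,r))$.

\begin{definition}\label{D:1.1}
A \emph{gauge} on $(\sX,d)$ is a continuous function $\rho:\sX\times(0,\infty)\to(0,\infty)$, strictly increasing in the second variable, for which there are $C\geq1$ and $\gamma_2\geq\gamma_1>0$ with
\begin{equation}\label{e:gauge}
C^{-1}\Big(\frac Rr\Big)^{\gamma_1}\leq\frac{\rho(x,R)}{\rho(y,r)}\leq C\Big(\frac Rr\Big)^{\gamma_2}
\quad\hbox{whenever } r\leq R\hbox{ and }d(x,y)\leq R.
\end{equation}
A map $\Phi:\sX\to\R^n$ is a \emph{$\rho$-embedding} if $|\Phi(x)-\Phi(y)|\asymp\rho(x,d(x,y))$ for $x\neq y$. We say ${\rm Euc}(\phi)$ holds if there are a gauge $\rho$, a $\rho$-embedding into some $\R^n$, a Radon measure $\mu$ on $\sX$ and a number $\alpha\in(0,2)$ such that
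\begin{equation}\label{e:euc}
\frac{V(x,r)}{\phi(r)}\asymp\frac{\mu(B(x,r))}{\rho(x,r)^\alpha}\quad\hbox{for } x\in\sX\hbox{ and }r>0.
\end{equation}
\end{definition}

A $\rho$-embedding is quasisymmetric. Condition ${\rm Euc}(\phi)$ involves no function space. It says that the capacities which balls ought to have are those of a classical $\alpha$-stable-like form on a Euclidean set.

Our main result is Theorem \ref{mainthm}. Under the usual volume conditions, it shows that $(\sX,d,m)$ carries a process with ${\bf HK}(\phi)$ if and only if ${\rm Euc}(\phi)$ holds. In that case the Dirichlet form of any such process is comparable to the $\alpha$-stable-like form on $\Phi(\sX)$ with respect to $\mu$. Moreover, there is an $A_1$ weight $w$ on a larger space $\R^N$ such that the diffusion generated by $w^{-1}\dv(w\nabla)$, watched on $\Phi(\sX)$ with the clock given by the \emph{original} measure $m$, is a pure jump process whose jump kernel is pointwise comparable to the given one. As a by-product, ${\bf HK}(\phi)$ is an open-ended property (Corollary \ref{C:open}).

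Trace representations were previously available in two situations. A stable subordination of a diffusion on $\sX$ is the trace of a product diffusion on $\sX\times[0,\infty)$, see \cite{MO,ST}; this needs a diffusion on $\sX$, and the product inherits its anomalous behavior. When $\phi(r)=r^\beta$ with $\beta<2$, the Dirichlet space is the trace of a Sobolev space on a hyperbolic filling, with comparable energies \cite{BBS,CKKSS,CGKS}; see \cite{DFM} for weighted Euclidean spaces. These constructions rest on Lipschitz partitions of unity. The model for ${\rm Euc}(\phi)$ is the theorem of Kajino and Murugan \cite{KM1} that the walk dimension of a diffusion satisfying the elliptic Harnack inequality can be brought arbitrarily close to $2$ by a quasisymmetric change of metric and a time change. It can never be brought below $2$, and on the Vicsek set it cannot be brought to $2$. For jump processes we always get strictly below $2$. This is what makes Assouad's embedding theorem applicable and the weight $w$ integrable.

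The proof has two main steps. The first uses non-locality: the energy of a cut-off function is a sum over scales, so it is small at some scale. From this gain we build $\rho$ and $\mu$ one scale at a time. The plan of turning small discrete capacities into a quasisymmetric metric is that of Carrasco Piaggio \cite{CP} and of \cite{KM1} (see also \cite{BK}), and the redistribution of mass goes back to \cite{VK}. We carry it out by a self-contained subdivision scheme.

The second step addresses the fact that comparable energies need not have comparable jump kernels. The size of $w$ is dictated by \eqref{e:euc}, but a bounded change of $w$ may make the hitting distribution singular with respect to $m$. We therefore start from a different weight $w_0$, whose diffusion never hits $\Phi(\sX)$ and whose Green function $G$ is comparable there to the given jump kernel. We then set $w=U^2w_0$, where $U$ is the Green potential of $m$. The jump kernel of the trace turns out to be exactly $G$. For $w_0=1$ and Hausdorff measure on a $d$-set, this $w$ is the special weight of David, Engelstein and Mayboroda \cite{DEM}. The freedom to choose $w_0$ lets us prescribe $m$ and $\phi$ independently.

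Section \ref{S:2} contains the definitions, the known results that we use, and the main theorem. The embedding is constructed in Section \ref{S:3} and the diffusion in Section \ref{S:4}. The main theorem and its corollary are derived in Section \ref{S:5}.

\section{Conditions and main theorem}\label{S:2}

In what follows, $(\sX,d)$ is a complete separable metric space with at least two points, and $m$ is a Borel measure for which every open ball $B(x,r)$ has finite positive volume $V(x,r)$. The space may be bounded, and $m$ may have atoms. Euclidean open balls are denoted by $\bB(z,r)$. We write $f\lesssim g$ if $f\leq Cg$ with $C$ independent of the points, scales and functions involved, and $f\asymp g$ if $f\lesssim g\lesssim f$. For closed $F\subset\R^n$, $\Lip_c(F)$ is the space of compactly supported Lipschitz functions on $F$. These are the restrictions to $F$ of the functions in $\Lip_c(\R^n)$.

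\begin{definition}
Condition {\rm(VD)} means that $m$ is doubling, that is, $V(x,2r)\lesssim V(x,r)$. Condition {\rm(QRVD)} means that there are $\lambda\geq2$ and $C>1$ with $V(x,\lambda r)\geq CV(x,r)$ whenever $d(x,\sX\setminus\{x\})\leq r<\diam(\sX)/\lambda$.
\end{definition}

\subsection{Nets, gauges and weighted diffusions}

An \emph{$r$-net} is a maximal set of points with mutual distances at least $r$. The balls of radius $r$ about its points cover the space. Under (VD), closed balls are compact, and for each $K$ the balls of radius $Kr$ about the points of an $r$-net have bounded overlap.

If $\rho$ is a gauge and $\varrho$ is a metric with $\varrho(x,y)\asymp\rho(x,d(x,y))$, then by \eqref{e:gauge} there is $K\geq1$ with $2\rho(x,r)\leq\rho(x,Kr)$ and
\begin{equation}\label{e:balls}
B(x,r/K)\subset\{y:\varrho(x,y)<\rho(x,r)\}\subset B(x,Kr).
\end{equation}
So $d$ and $\varrho$ have the same open sets and bounded sets, and a measure that is doubling for $d$ is doubling for $\varrho$. In particular, under (VD) a $\rho$-embedding is a homeomorphism onto a closed set. We identify $\sX$ with this set.

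An \emph{$A_1$ weight} on $\R^N$ is a locally integrable function $w>0$ such that $w(\bB):=\int_\bB w\,dz\lesssim|\bB|\operatorname{ess\,inf}_\bB w$ for all balls $\bB$. The measure $w\,dz$ is then doubling and supports a Poincar\'e inequality \cite{FKS}. The closure $(\sD_w,\sW_w)$ in $L^2(\R^N;w\,dz)$ of
\[
\sD_w(u,u):=\int_{\R^N}|\nabla u|^2w\,dz,\qquad u\in C_c^\infty(\R^N),
\]
is a strongly local regular Dirichlet form, and $\Lip_c(\R^N)\subset\sW_w$. By \cite{St}, its diffusion $Z^w$ is conservative, can be started from every point, and has a jointly continuous transition density $q$ with respect to $w\,dz$ satisfying
\begin{equation}\label{e:gauss}
\frac{c_1e^{-c_2|z-z'|^2/t}}{w(\bB(z,\sqrt t))}\leq q(t,z,z')\leq\frac{c_3e^{-c_4|z-z'|^2/t}}{w(\bB(z,\sqrt t))}\quad\hbox{for all }t>0.
\end{equation}
Functions in the extended Dirichlet space $\sW_{w,e}$ are taken to be quasi-continuous.

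Let $\nu$ be a Radon measure on $\R^N$ with support $F$. We call $\nu$ \emph{admissible} for $w$ if it charges no set of zero capacity, and every $u\in\sW_w$ that vanishes $\nu$-a.e. vanishes q.e. on $F$. This says that $\nu$ is smooth with quasi-support $F$, see \cite[Theorem 3.3.5]{CF}. The time change of $Z^w$ by the additive functional with Revuz measure $\nu$ is then called the \emph{trace} of $Z^w$ on $(F,\nu)$. By \cite[Theorem 6.2.1]{FOT}, its Dirichlet form is
\begin{equation}\label{e:trace}
\begin{split}
\check\sF&=\sW_{w,e}|_F\cap L^2(F;\nu),\\
\check\sE(f,f)&=\min\{\sD_w(u,u):u\in\sW_{w,e},\ u=f\hbox{ q.e. on }F\},
\end{split}
\end{equation}
and $\Lip_c(F)$ is a core for it. We use the following formula for $\check\sE$.

\begin{proposition}[{\cite[Theorems 3.4.8 and 5.5.9]{CF}}]\label{P:feller}
Let $F\subset\R^N$ be a closed Lebesgue null set whose hitting time $\sigma_F$ by $Z^w$ is a.s. finite from every point of $\Omega:=\R^N\setminus F$. Put $Hu(z):=\bE_z[u(Z^w_{\sigma_F})]$, and let $P^\Omega_t$ be the semigroup of $Z^w$ killed at $\sigma_F$. For $u\in\sW_{w,e}$, the function $Hu$ is a quasi-continuous element of $\sW_{w,e}$, it minimizes $\sD_w$ among the functions equal to $u$ q.e. on $F$, and
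\[
\sD_w(Hu,Hu)=\frac12\int_{\{x\neq y\}}(u(x)-u(y))^2\,\Theta(dx,dy).
\]
Here the Feller measure $\Theta$ on $F\times F$ is determined, for bounded Borel $f,g\geq0$, by
\begin{equation}\label{e:feller}
\int f(x)g(y)\,\Theta(dx,dy)=\lim_{t\downarrow0}\frac1t\int_\Omega(Hf-P_t^\Omega Hf)\,Hg\,w\,dz.
\end{equation}
\end{proposition}

The other terms of the general formula in \cite{CF} vanish here: $\sD_w$ is strongly local, its energy measures do not charge $F$, and $H1=1$.

\subsection{Main result of this paper}

Let $\phi$ be an increasing homeomorphism of $[0,\infty)$ such that, for some $\beta_2\geq\beta_1>0$,
\begin{equation}\label{e:phi}
(R/r)^{\beta_1}\lesssim\phi(R)/\phi(r)\lesssim(R/r)^{\beta_2}\quad\hbox{for }0<r\leq R.
\end{equation}
Given a symmetric Borel kernel $J\geq0$ on $\sX\times\sX$, set
\[
\sE(u,u):=\frac12\iint_{x\neq y}(u(x)-u(y))^2J(x,y)\,m(dx)m(dy)
\]
and $\sF:=\{u\in L^2(\sX;m):\sE(u,u)<\infty\}$. This form is closed by Fatou's lemma. It is not assumed to be regular.

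\begin{definition}\label{D:cond}
\begin{enumerate}[(a)]
\item ${\bf J}_\phi$ is the condition
\[
J(x,y)\asymp\frac1{V(x,d(x,y))\phi(d(x,y))}\quad\hbox{for }x\neq y.
\]
\item ${\bf HK}(\phi)$ is the condition that $(\sE,\sF)$ is a regular Dirichlet form with a heat kernel satisfying, for all $t>0$ and a.e. $x,y\in\sX$,
\[
p(t,x,y)\asymp\frac1{V(x,\phi^{-1}(t))}\wedge\frac t{V(x,d(x,y))\phi(d(x,y))}.
\]
\item ${\rm Cap}(\phi)_\leq$ is the condition that for all $x\in\sX$ and $r>0$ there is a Borel function $\eta$ with $\1_{B(x,r)}\leq\eta\leq\1_{B(x,2r)}$ and $\sE(\eta,\eta)\lesssim V(x,r)/\phi(r)$.
\item ${\rm Tr}(\phi)$ is the condition that there are a gauge $\rho$, a $\rho$-embedding of $\sX$ in some $\R^N$, and an $A_1$ weight $w$ on $\R^N$ with
\begin{equation}\label{e:wvol}
w(\bB(x,\rho(x,r)))\asymp\rho(x,r)^2\,\frac{V(x,r)}{\phi(r)}\quad\hbox{for }x\in\sX\hbox{ and }r>0,
\end{equation}
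such that $m$ is admissible for $w$, and the trace of $Z^w$ on $(\sX,m)$ satisfies $\check\sF=\sF$ and
\[
\check\sE(f,f)=\frac12\iint_{x\neq y}(f(x)-f(y))^2\check J(x,y)\,m(dx)m(dy)
\]
for a symmetric kernel with $\check J(x,y)\asymp J(x,y)$ for $x\neq y$.
\end{enumerate}
\end{definition}

\begin{remark}\label{R:known}
\begin{enumerate}[(i)]
\item Under (VD), it suffices to check ${\rm Cap}(\phi)_\leq$ for $r<\diam(\sX)/3$. For $r>\diam(\sX)$ take $\eta=1$, and for the remaining $r$ take a maximum of boundedly many cut-off functions of radius $r/4$.
\item Under (VD) and ${\bf J}_\phi$, summation over dyadic annuli gives
\begin{equation}\label{e:tail}
\int_{\sX\setminus B(x,r)}J(x,y)\,m(dy)\lesssim1/\phi(r).
\end{equation}
\item Suppose that (VD) and (QRVD) hold and that $(\sE,\sF)$ is regular. Then, by \cite[Theorem 1.7]{Mu} and after changing $J$ on a null set,
\begin{equation}\label{e:known}
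{\bf HK}(\phi)\Longleftrightarrow{\bf J}_\phi+{\rm Cap}(\phi)_\leq.
\end{equation}
The implication from left to right is due to \cite{CKW,Ma}; see also \cite[Remark 2.7]{CC1}.
\end{enumerate}
\end{remark}

\begin{theorem}\label{mainthm}
Suppose that {\rm(VD)} and ${\bf J}_\phi$ hold. Then
\[
{\rm Cap}(\phi)_\leq\Longleftrightarrow{\rm Euc}(\phi)\Longleftrightarrow{\rm Tr}(\phi).
\]
If these conditions hold and $\sX\subset\R^n$, $\mu$ and $\alpha\in(0,2)$ are as in ${\rm Euc}(\phi)$, then $(\sE,\sF)$ is regular, the Euclidean Lipschitz class $\Lip_c(\sX)$ is a core, and
\begin{equation}\label{e:classical}
\sE(f,f)\asymp\iint_{x\neq y}\frac{(f(x)-f(y))^2}{\mu(\bB(x,|x-y|))\,|x-y|^\alpha}\,\mu(dx)\mu(dy)\quad\hbox{for }f\in\Lip_c(\sX).
\end{equation}
If {\rm(QRVD)} also holds, then each of the three conditions is equivalent to ${\bf HK}(\phi)$.
\end{theorem}

By \eqref{e:known}, all these conclusions apply to every process with (VD), (QRVD) and ${\bf HK}(\phi)$. In particular they apply to the reflected processes of \cite{CC1}.

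\begin{corollary}\label{C:open}
Suppose that {\rm(VD)} and {\rm(QRVD)} hold.
\begin{enumerate}[\rm(a)]
\item If $(\sE,\sF)$ satisfies ${\bf HK}(\phi)$, then for some $\theta>1$ there is a process on $(\sX,d,m)$ with ${\bf HK}(\phi^\theta)$. Its subordination by the $(1/\theta)$-stable subordinator has jump kernel comparable to $J$.
\item The set of $\beta>0$ for which $(\sX,d,m)$ carries a process with ${\bf HK}(r^\beta)$ is an open interval $(0,\beta_*)$, where $\beta_*\in[2,\infty]$.
\end{enumerate}
\end{corollary}

On spaces that carry a diffusion with sub-Gaussian bounds, the admissible scale functions were determined in \cite{LM}.

\begin{remark}
The bound $\alpha<2$ cannot be lowered. Let $\sX=\R$ with Lebesgue measure and $\phi(r)=r^\beta$, where $1<\beta<2$. Put $a_i=\rho(i/L,1/L)$ for $1\leq i\leq L$. The triangle inequality gives $\sum_ia_i\gtrsim1$, so $\sum_ia_i^\alpha\gtrsim1\wedge L^{1-\alpha}$. On the other hand, $\sum_ia_i^\alpha\lesssim L^{1-\beta}$ by \eqref{e:euc}. Letting $L\to\infty$ gives $\alpha\geq\beta$.
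\end{remark}

\section{A Euclidean embedding}\label{S:3}

Most of this section is devoted to the following statement. Its converse is proved in Subsection \ref{S:3.4}.

\begin{proposition}\label{P:euc}
Conditions {\rm(VD)}, ${\bf J}_\phi$ and ${\rm Cap}(\phi)_\leq$ imply ${\rm Euc}(\phi)$.
\end{proposition}

These three conditions are in force in Subsections \ref{S:3.1}--\ref{S:3.3}.

\subsection{Cut-off functions with small oscillation}\label{S:3.1}

Let $\osc(u;x,r):=\sup_{y,z\in B(x,r)}|u(y)-u(z)|$, which is lower semicontinuous in $x$. Define
\begin{align*}
D_r(u)&:=\frac1{\phi(r)}\int_\sX\frac1{V(x,r)}\int_{B(x,r)}(u(x)-u(y))^2\,m(dy)m(dx),\\
\sE^{(r)}(u)&:=\iint_{0<d(x,y)<r}(u(x)-u(y))^2J(x,y)\,m(dx)m(dy).
\end{align*}
By \eqref{e:phi} and ${\bf J}_\phi$, the sum of $1/(V(x,s)\phi(s))$ over the radii $s=2^{-j}r>d(x,y)$ is at most $CJ(x,y)$. Hence
\begin{equation}\label{e:scales}
\sum_{j\geq0}D_{2^{-j}r}(u)\lesssim\sE^{(r)}(u).
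\end{equation}

For $r>0$, take an $r$-net $\{x_i\}$, put $B_i:=B(x_i,r)$, and let $\eta_i$ be the function given by ${\rm Cap}(\phi)_\leq$ for this ball. Set
\[
\chi_i:=\frac{\eta_i}{\sum_j\eta_j},\qquad\Pi_ru:=\sum_iu_{B_i}\chi_i,
\]
where $u_{B_i}$ is the $m$-average of $u$ on $B_i$. We have $\chi_i=\eta_i/(1\vee\sum'_j\eta_j)$, where $\sum'$ runs over the boundedly many $j$ with $d(x_i,x_j)<4r$. Thus $|\chi_i(x)-\chi_i(y)|\leq2\sum'_j|\eta_j(x)-\eta_j(y)|$, and
\begin{equation}\label{e:chi}
\sE(\chi_i,\chi_i)\lesssim m(B_i)/\phi(r).
\end{equation}

\begin{lemma}\label{L:smooth}
Let $u\in L^2(\sX;m)$. The value $\Pi_ru(x)$ lies between the infimum and the supremum of $u$ on $B(x,3r)$, and
\[
\frac1{\phi(r)}\int_\sX\Big(\osc(\Pi_ru;x,4r)^2+(\Pi_ru(x)-u(x))^2\Big)m(dx)+\sE^{(r)}(\Pi_ru)\lesssim D_{7r}(u).
\]
\end{lemma}

\begin{proof}
If $\chi_i(y)\neq0$, then $B_i\subset B(y,3r)$. This gives the first claim. With Jensen's inequality and (VD), it also gives
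\[
(\Pi_ru(y)-u(x))^2\lesssim\frac1{V(x,7r)}\int_{B(x,7r)}(u(z)-u(x))^2\,m(dz)\quad\hbox{for }y\in B(x,4r),
\]
which bounds the integral. If $x\in B_j$ and $d(x,y)<r$, then
\[
\Pi_ru(x)-\Pi_ru(y)=\sum_{i:\,d(x_i,x_j)<4r}(u_{B_i}-u_{B_j})(\chi_i(x)-\chi_i(y)).
\]
So by \eqref{e:chi},
\[
\sE^{(r)}(\Pi_ru)\lesssim\sum_j\sum_{i:\,d(x_i,x_j)<4r}(u_{B_i}-u_{B_j})^2\,\frac{m(B_j)}{\phi(r)}\lesssim D_{7r}(u).
\]
The last step uses Jensen's inequality, the inclusion $B_i\subset B(x,7r)$ for $x\in B_j$, and bounded overlap.
\end{proof}

The next lemma is where non-locality is essential.

\begin{lemma}\label{L:key}
For every $\eps\in(0,1)$ there is $\delta_0>0$ with the following property. For all $\delta\in(0,\delta_0]$, $x_0\in\sX$ and $r>0$, there is a Borel function $\zeta$ with $\1_{B(x_0,r)}\leq\zeta\leq\1_{B(x_0,2r)}$,
\[
\sup_{x\in\sX}\osc(\zeta;x,4\delta r)\leq\eps\quad\hbox{and}\quad
\int_\sX\osc(\zeta;x,4\delta r)^2\,m(dx)\leq\eps\,\frac{\phi(\delta r)}{\phi(r)}V(x_0,r).
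\]
\end{lemma}

\begin{proof}
Let $f:\sX\to[0,1]$ be $(3/r)$-Lipschitz, equal to $1$ on $B(x_0,4r/3)$ and to $0$ off $B(x_0,5r/3)$. Put $a:=\eps/100$ and $u:=\Pi_{ar}f$. Below, $C_a$ denotes constants that may depend on $a$ but not on $x_0$, $r$, $\delta$ or $L$. The function $u$ is a combination of at most $C_a$ functions $\chi_i$ with coefficients in $[0,1]$. So $\sE(u,u)\leq C_aV(x_0,r)/\phi(r)$ by \eqref{e:chi}. Given an integer $L\geq1$, by \eqref{e:scales} there is $s\in\{2^{-j}ar:1\leq j\leq L\}$ with
\[
D_{7s}(u)\leq\frac{C_a}L\,\frac{V(x_0,r)}{\phi(r)}.
\]
Let $\delta\leq\delta_0:=2^{-L}a/7$, $v:=\Pi_su$ and $\zeta:=\Pi_{\delta r}v$. Using Lemma \ref{L:smooth}, then \eqref{e:scales} with $7\delta r\leq s$, and then Lemma \ref{L:smooth} again, we get
\[
\frac1{\phi(\delta r)}\int_\sX\osc(\zeta;x,4\delta r)^2\,m(dx)\lesssim D_{7\delta r}(v)\lesssim\sE^{(s)}(v)\lesssim D_{7s}(u).
\]
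The integral bound follows by taking $L$ large in terms of $\eps$. The value $\zeta(x)$ lies between the infimum and the supremum of $f$ on $B(x,9ar)$. As $9a<1/3$, we have $\1_{B(x_0,r)}\leq\zeta\leq\1_{B(x_0,2r)}$. Finally, $\osc(\zeta;x,4\delta r)\leq\osc(f;x,10ar)\leq60a\leq\eps$.
\end{proof}

\subsection{The gauge and the measure}\label{S:3.2}

Let $\eps\in(0,1)$, to be fixed shortly. Take $\delta\leq\delta_0\wedge\frac14$ so small that $\phi(\delta r)\leq\eps\phi(r)$ for all $r$. For $k\in\Z$, put
\[
r_k:=\delta^k,\qquad\tau_k:=\phi(r_{k+1})/\phi(r_k).
\]
Then $\tau_k\leq\eps$, and $\inf_k\tau_k>0$ by \eqref{e:phi}. Let $\sN_k$ be an $r_k$-net. By assigning each point to a nearest point of $\sN_k$, partition $\sX$ into Borel \emph{cells of level $k$}, denoted $Q_{k,z}$, with $B(z,r_k/2)\subset Q_{k,z}\subset B(z,r_k)$ for $z\in\sN_k$. Let $\zeta_{k,z}$ be the function of Lemma \ref{L:key} for the ball $B(z,r_k)$, and define
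\[
\xi_{k,z}:=\frac{\zeta_{k,z}}{\sum_{z'\in\sN_k}\zeta_{k,z'}},\qquad
S_ku:=\sum_{z\in\sN_k}u(z)\xi_{k,z},
\]
\[
\sigma_k(x):=2\sum_{z\in\sN_k}\osc(\zeta_{k,z};x,4r_{k+1}).
\]
Clearly $|S_ku(x)-u(x)|\leq\osc(u;x,3r_k)$. Moreover,
\begin{equation}\label{e:subdiv}
\osc(S_ku;x,3r_{k+1})\leq\Big(\inf_{B(x,r_{k+1})}\sigma_k\Big)\osc(u;x,3r_k).
\end{equation}
Indeed, for $y,y'\in B(x,3r_{k+1})$,
\[
S_ku(y)-S_ku(y')=\sum_{z\in\sN_k\cap B(x,3r_k)}(u(z)-u(x))(\xi_{k,z}(y)-\xi_{k,z}(y')).
\]
Since $\sum_z\zeta_{k,z}\geq1$, for every $x'\in B(x,r_{k+1})$ we have
\[
\sum_z|\xi_{k,z}(y)-\xi_{k,z}(y')|\leq2\sum_z|\zeta_{k,z}(y)-\zeta_{k,z}(y')|\leq\sigma_k(x').
\]

Only points $z\in B(x,3r_k)$ contribute to $\sigma_k(x)$. By Lemma \ref{L:key} there is therefore $C_1\geq1$, depending only on (VD), such that
\[
\sigma_k\leq C_1\eps\quad\hbox{and}\quad\int_Q\sigma_k^2\,dm\leq C_1\eps\tau_k\,m(Q)\quad\hbox{for every cell $Q$ of level }k.
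\]
Next, consider the kernels
\[
K_r(x,y):=\frac{e^{-d(x,y)/r}}{\int_\sX e^{-d(z,y)/r}m(dz)},\quad\hbox{for which}\quad\int_\sX K_r(x,y)\,m(dx)=1.
\]
The denominator is comparable to $V(y,r)$. So there is $A\geq1$, depending only on (VD), such that for all $x$ and $r$,
\begin{equation}\label{e:A}
\int_{B(x,r)}K_r(x,y)\,m(dy)\geq\frac eA,\qquad
\int_\sX e^{\frac{d(x,y)}{2r}}\big(K_r(x,y)+K_r(y,x)\big)m(dy)\leq A.
\end{equation}

We now fix $\eps:=1/(32A^2C_1)$, and then $\delta$ as above. Last, we fix $\alpha\in(1,2)$ so close to $2$ that $s^\alpha\leq s^2+\eps\inf_k\tau_k$ for all $s\in[0,1]$. Then
\begin{equation}\label{e:sigma}
\sigma_k^\alpha\leq C_1\eps\quad\hbox{and}\quad\int_Q\sigma_k^\alpha\,dm\leq2C_1\eps\tau_k\,m(Q)\quad\hbox{for every cell $Q$ of level }k.
\end{equation}

\begin{lemma}\label{L:dens}
There are functions $\lambda_k:\sX\to(0,\infty)$ and $b_k:\sX\to[\frac12,1]$, $k\in\Z$, with $b_k$ constant on the cells of level $k$, such that the following hold with $h_k:=A\tau_k^{-1}\sigma_k^\alpha+b_k$.
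\begin{enumerate}[\rm(a)]
\item $\lambda_k(y)\leq e^{d(x,y)/r_k}\lambda_k(x)$ for $x,y\in\sX$.
\item $\int_Qh_k\lambda_k\,dm=\int_Q\lambda_k\,dm$ for every cell $Q$ of level $k$.
\item $\lambda_{k+1}(x)=\int_\sX K_{r_{k+1}}(x,y)h_k(y)\lambda_k(y)\,m(dy)$.
\item $\big(\inf_{B(x,r_{k+1})}\sigma_k^\alpha+\frac{\tau_k}{2A}\big)\lambda_k(x)\leq\tau_k\lambda_{k+1}(x)\leq\frac14\lambda_k(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\lambda_k$ is given and satisfies (a). It varies by a factor of at most $e^2$ on a cell $Q$ of level $k$, so by \eqref{e:sigma},
\[
\int_QA\tau_k^{-1}\sigma_k^\alpha\lambda_k\,dm\leq2e^2AC_1\eps\int_Q\lambda_k\,dm\leq\frac12\int_Q\lambda_k\,dm.
\]
Hence there is a unique value $b_k|_Q\in[\frac12,1]$ for which (b) holds. Define $\lambda_{k+1}$ by (c). By (a) and \eqref{e:A},
\[
A^{-1}\lambda_k(x)\inf_{B(x,r_{k+1})}h_k\leq\lambda_{k+1}(x)\leq A\lambda_k(x)\sup_\sX h_k.
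\]
Since $\tau_kh_k\leq AC_1\eps+\eps\leq1/(16A)$, this gives (d). Property (a) for $\lambda_{k+1}$ is inherited from the first variable of $K_{r_{k+1}}$.

Start this recursion at level $-L$ from a positive constant. The recursion is homogeneous, so we can normalize it by $\lambda_0(o)=1$ for a fixed point $o$. For each $k$, by (a) and (d), the functions $\log\lambda_k$ are equi-Lipschitz and bounded at $o$, uniformly in $L$. Along a subsequence $L\to\infty$, all $\lambda_k$ converge locally uniformly and all $b_k$ converge pointwise. Properties (a)--(d) pass to the limit; for (c), use (a), \eqref{e:A} and dominated convergence.
\end{proof}

Define $\rho_k:=(\phi(r_k)\lambda_k)^{1/\alpha}$. By Lemma \ref{L:dens}, for some $c>0$,
\begin{equation}\label{e:rho}
\begin{gathered}
\rho_k(y)\leq e^{d(x,y)/r_k}\rho_k(x),\\
\Big(c\vee\inf_{B(x,r_{k+1})}\sigma_k\Big)\rho_k(x)\leq\rho_{k+1}(x)\leq\tfrac12\rho_k(x).
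\end{gathered}
\end{equation}
Set $\rho(x,r_k):=\rho_k(x)$ and interpolate linearly in $r$. By \eqref{e:rho}, $\rho$ is a gauge.

\begin{lemma}\label{L:mu}
There is a Radon measure $\mu$ on $\sX$ for which \eqref{e:euc} holds.
\end{lemma}

\begin{proof}
Fix $x\in\sX$ and $k\in\Z$. Put $g(y):=e^{-2d(x,y)/r_k}$ and $I_j:=\int g\lambda_j\,dm$ for $j\geq k$. By Lemma \ref{L:dens}(a) and (VD), $I_k\asymp\lambda_k(x)V(x,r_k)$. By Lemma \ref{L:dens}(c),
\[
I_{j+1}=\int_\sX\hat g\,h_j\lambda_j\,dm,\quad\hbox{where }\hat g(y):=\int_\sX g(z)K_{r_{j+1}}(z,y)\,m(dz).
\]
Let $s:=4r_{j+1}/r_k\leq1$. The ratio $g(z)/g(y)$ lies between the powers $-s$ and $s$ of $e^{d(y,z)/(2r_{j+1})}$. By Jensen's inequality and \eqref{e:A}, $A^{-s}\leq\hat g/g\leq A^s$. Also, $g$ varies by a factor of at most $e^{4r_j/r_k}$ on each cell of level $j$. With Lemma \ref{L:dens}(b), this gives $|\log(I_{j+1}/I_j)|\lesssim r_j/r_k$. These bounds are summable, so
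\begin{equation}\label{e:Ij}
I_j\asymp\lambda_k(x)V(x,r_k)\quad\hbox{for all }j\geq k.
\end{equation}
In particular, $\int_{B(x,r_k)}\lambda_j\,dm\lesssim\lambda_k(x)V(x,r_k)$ for every $x$. Hence $\int_Q\lambda_j\,dm\lesssim\int_Q\lambda_k\,dm$ for every cell $Q$ of level $k$. Summing over cells, for $M\geq3$ we get
\[
\int_{\sX\setminus B(x,Mr_k)}g\lambda_j\,dm\lesssim\int_{\sX\setminus B(x,(M-2)r_k)}g\lambda_k\,dm\lesssim e^{-M/2}\lambda_k(x)V(x,r_k).
\]
By \eqref{e:Ij}, for a fixed large $M$ we have $\int_{B(x,Mr_k)}\lambda_j\,dm\gtrsim\lambda_k(x)V(x,r_k)$.

Let $\mu$ be a vague limit point of $\lambda_jm$ as $j\to\infty$. Then, for all $x$ and $k$,
\[
\mu(B(x,r_k))\lesssim\lambda_k(x)V(x,r_k)\lesssim\mu(B(x,2Mr_k)).
\]
The middle term equals $\rho(x,r)^\alpha V(x,r)/\phi(r)$ at $r=r_k$. This function changes by a bounded factor when $r$ does, so \eqref{e:euc} follows.
\end{proof}

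\subsection{Proof of Proposition \ref{P:euc}}\label{S:3.3}

The gauge has been made large enough to satisfy the triangle inequality along arbitrary chains.

\begin{lemma}\label{L:metric}
There is a metric $\varrho$ on $\sX$ with $\varrho(x,y)\asymp\rho(x,d(x,y))$ for $x\neq y$.
\end{lemma}

\begin{proof}
Put $\bar\rho(x,y):=\rho(x,d(x,y))+\rho(y,d(x,y))$ for $x\neq y$, and $\bar\rho(x,x):=0$. The two terms are comparable by \eqref{e:gauge}. Let $\varrho(x,y)$ be the infimum of $\sum_i\bar\rho(x_{i-1},x_i)$ over finite chains from $x$ to $y$. Then $\varrho$ is a pseudometric and $\varrho\leq\bar\rho$. We prove the reverse bound.

Let $x\neq y$, and choose $k$ with $7r_k\leq d(x,y)<7r_{k-1}$. Define
\[
u_k:=\rho_k(x)\1_{B(x,4r_k)},\qquad u_{j+1}:=S_ju_j\quad\hbox{for }j\geq k.
\]
We claim that
\begin{equation}\label{e:oscu}
\osc(u_j;z,3r_j)\leq e^7\rho_j(z)\quad\hbox{for }z\in\sX\hbox{ and }j\geq k.
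\end{equation}
For $j=k$, the left side vanishes unless $d(x,z)<7r_k$, and in that case we use the first line of \eqref{e:rho}. The induction step follows from \eqref{e:subdiv} and the second line of \eqref{e:rho}.

It follows that $|u_{j+1}-u_j|\leq e^7\rho_j$. So $u_j$ converges pointwise to a function $u$ with $|u-u_j|\leq2e^7\rho_j$. As $\sum_{j\geq k}2r_j<3r_k$, the value $u(z)$ lies between the infimum and the supremum of $u_k$ on $B(z,3r_k)$. Thus $0\leq u\leq\rho_k(x)$, $u(x)=\rho_k(x)$, and $u=0$ off $B(x,7r_k)$. In particular $u(y)=0$.

If $r_{j+1}<d(z,z')\leq r_j$ with $j\geq k$, then \eqref{e:oscu} gives
\[
|u(z)-u(z')|\lesssim\rho_j(z)+\rho_j(z')\lesssim\bar\rho(z,z').
\]
If $d(z,z')>r_k$ and $u(z)\neq u(z')$, then one of the two points lies in $B(x,7r_k)$, and $|u(z)-u(z')|\leq\rho_k(x)\lesssim\bar\rho(z,z')$. Summing along a chain, we obtain $\bar\rho(x,y)\asymp\rho_k(x)=u(x)-u(y)\lesssim\varrho(x,y)$.
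\end{proof}

\begin{proof}[Proof of Proposition \ref{P:euc}]
By \eqref{e:balls}, $m$ is doubling for $\varrho$, so $(\sX,\varrho)$ is a doubling metric space. Fix $\kappa\in(\alpha/2,1)$. By Assouad's theorem \cite{As}, $(\sX,\varrho^\kappa)$ has a bi-Lipschitz embedding in some $\R^n$. This is a $\rho^\kappa$-embedding. By Lemma \ref{L:mu}, ${\rm Euc}(\phi)$ holds with the gauge $\rho^\kappa$ and the exponent $\alpha/\kappa<2$.
\end{proof}

\subsection{Energy of Lipschitz functions}\label{S:3.4}

Suppose that $\sX$ is $\rho$-embedded in $\R^n$. By \eqref{e:gauge}, there is $c>0$ such that the Euclidean distance from $B(x,r)$ to $\sX\setminus B(x,2r)$ is at least $c\rho(x,r)$. Hence
\begin{equation}\label{e:lipcut}
\eta_{x,r}(z):=\Big(1-\frac{\dist(z,B(x,r))}{c\rho(x,r)}\Big)^+,\qquad z\in\R^n,
\end{equation}
where $\dist$ is Euclidean, satisfies $\1_{B(x,r)}\leq\eta_{x,r}\leq\1_{B(x,2r)}$ on $\sX$.

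\begin{proposition}\label{P:core}
Suppose that {\rm(VD)} and ${\rm Euc}(\phi)$ hold. Let $0<\theta<1+\gamma_1(2-\alpha)/\beta_2$, and suppose that $J$ satisfies ${\bf J}_{\phi^\theta}$. Then ${\rm Cap}(\phi^\theta)_\leq$ holds, and $(\sE,\sF)$ is regular with the Euclidean Lipschitz class $\Lip_c(\sX)$ as a core.
\end{proposition}

\begin{proof}
For $s\leq r$, by \eqref{e:euc}, Fubini's theorem and (VD),
\begin{align*}
\int_{B(x,r)}\frac{\rho(y,s)^\alpha}{\phi(s)}\,m(dy)&\asymp\int_{B(x,r)}\frac{\mu(B(y,s))}{V(y,s)}\,m(dy)\\
&\lesssim\mu(B(x,2r))\lesssim\rho(x,r)^\alpha\frac{V(x,r)}{\phi(r)}.
\end{align*}
Put $\eps_0:=\gamma_1(2-\alpha)-\beta_2(\theta-1)^+>0$. By \eqref{e:gauge} and \eqref{e:phi},
\[
\int_{B(x,r)}\frac{\rho(y,s)^2}{\phi(s)^\theta}\,m(dy)\lesssim\Big(\frac sr\Big)^{\eps_0}\rho(x,r)^2\frac{V(x,r)}{\phi(r)^\theta}.
\]
Let $f$ vanish off $B(x,r)$, with $|f|\leq1$ and Euclidean Lipschitz constant at most $1/\rho(x,r)$. Splitting into dyadic annuli and using \eqref{e:tail} for $\phi^\theta$, we get
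\[
\sE(f,f)\lesssim\int_{B(x,r)}\Big(\sum_{j\geq0}\frac{\rho(y,2^{-j}r)^2}{\rho(x,r)^2\phi(2^{-j}r)^\theta}+\frac1{\phi(r)^\theta}\Big)m(dy)\lesssim\frac{V(x,r)}{\phi(r)^\theta}.
\]
Hence $\Lip_c(\sX)\subset\sF$, and ${\rm Cap}(\phi^\theta)_\leq$ holds with the functions \eqref{e:lipcut}.

Build $\chi_i$ and $\Pi_r$ from these functions, so that $\chi_i\in\Lip_c(\sX)$. Write $\|u\|_\sF^2:=\sE(u,u)+\|u\|_2^2$. By bounded overlap and \eqref{e:chi}, $\|\sum_ia_i\chi_i\|_\sF^2\leq C_r\sum_ia_i^2m(B_i)$. So for $u\in\sF$, the series $\Pi_ru$ converges in $\sF$ and lies in the closure of $\Lip_c(\sX)$. For $r\leq1$, by \eqref{e:tail}, Lemma \ref{L:smooth} and \eqref{e:scales}, all applied with $\phi^\theta$,
\[
\|\Pi_ru-u\|_\sF^2\lesssim\sE^{(r)}(\Pi_ru)+\sE^{(r)}(u)+\phi(r)^{-\theta}\|\Pi_ru-u\|_2^2\lesssim\sE^{(7r)}(u).
\]
This tends to $0$ as $r\to0$. Thus $\Lip_c(\sX)$ is dense in $\sF$. It is also uniformly dense in $C_c(\sX)$.
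\end{proof}

\section{A diffusion with prescribed trace}\label{S:4}

This section is purely Euclidean. Let $F\subset\R^n$ be closed, let $m$ and $\mu$ be doubling measures on $(F,|\cdot|)$ with full support, and let $0<\alpha<2$. Define
\[
\Psi(x,r):=r^\alpha\,\frac{m(\bB(x,r))}{\mu(\bB(x,r))},\qquad x\in F,\ r>0.
\]
We assume that, for some $\gamma>0$,
\begin{equation}\label{e:Psi}
\Psi(x,R)\gtrsim(R/r)^\gamma\,\Psi(x,r)\quad\hbox{for }x\in F\hbox{ and }0<r\leq R.
\end{equation}
For $N>n$, regard $F$ as a Lebesgue null subset of $\R^N$, and put $\Omega:=\R^N\setminus F$. For $z\in\Omega$, let $\ell(z):=\dist(z,F)$ and let $\bar z$ be a Borel choice of a nearest point of $F$. Set
\[
v_0(x,r):=m(\bB(x,r))\Psi(x,r),\qquad v_1(x,r):=\frac{m(\bB(x,r))}{\Psi(x,r)}=\frac{\mu(\bB(x,r))}{r^\alpha},
\]
\[
W_i(z):=\ell(z)^{2-N}v_i(\bar z,\ell(z)),\qquad i=0,1.
\]
By doubling, $\Psi$, $v_0$ and $v_1$ change by bounded factors when $r$ changes by a bounded factor and $x$ moves by a bounded multiple of $r$.

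\begin{theorem}\label{T:trace}
For every sufficiently large $N$, there are an $A_1$ weight $w\asymp W_1$ on $\R^N$, smooth on $\Omega$, and a continuous function $G$ on $\{(x,z)\in F\times\R^N:x\neq z\}$, symmetric on $F\times F$, with the following properties.
\begin{enumerate}[\rm(a)]
\item $w(\bB(x,r))\asymp r^2v_1(x,r)$ and $G(x,z)\asymp1/v_0(x,|x-z|)$ for $x\in F$.
\item From every $z\in\Omega$, the diffusion $Z^w$ hits $F$ almost surely, and its hitting distribution is proportional to $G(x,z)m(dx)$.
\item The measure $m$ is admissible for $w$, and the trace of $Z^w$ on $(F,m)$ satisfies
\[
\check\sE(f,f)=\frac12\iint_{x\neq y}(f(x)-f(y))^2G(x,y)\,m(dx)m(dy)\quad\hbox{for }f\in\check\sF.
\]
\end{enumerate}
\end{theorem}

\subsection{Two weights}

\begin{lemma}\label{L:A1}
For $N$ large and $i=0,1$, the function $W_i$ is an $A_1$ weight on $\R^N$, and $W_i(\bB(x,R))\asymp R^2v_i(x,R)$ for $x\in F$ and $R>0$.
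\end{lemma}

\begin{proof}
By doubling there is $a>0$ such that $v_i(y,r)\gtrsim(r/R)^av_i(x,R)$ whenever $r\leq R$ and $|x-y|\leq2R$. Take $N>n$ with $N\geq a+2$. For $z\in\bB(x,R)\cap\Omega$ we have $\ell(z)<R$ and $|\bar z-x|<2R$, so
\begin{equation}\label{e:Wlow}
W_i(z)\gtrsim R^{2-N}v_i(x,R).
\end{equation}
For $r\leq R$, let $\{y_l\}$ be an $r$-net of $F\cap\bB(x,2R)$. By bounded overlap and \eqref{e:Psi},
\begin{equation}\label{e:sums}
\sum_lv_0(y_l,r)\lesssim\Big(\frac rR\Big)^\gamma v_0(x,R),\qquad
\sum_lv_1(y_l,r)\lesssim\Big(\frac rR\Big)^{-\alpha}v_1(x,R).
\end{equation}
The layer $\{z\in\bB(x,R):r/2\leq\ell(z)<r\}$ is covered by the balls $\bB(y_l,2r)$, and on its intersection with such a ball $W_i\lesssim r^{2-N}v_i(y_l,r)$. So the integral of $W_i$ over the layer is at most $C(r/R)^{2-\alpha}R^2v_i(x,R)$. Since $\alpha<2$, summing over $r=2^{-j}R$ gives $W_i(\bB(x,R))\lesssim R^2v_i(x,R)$.

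Together with \eqref{e:Wlow}, this proves the volume estimate and the $A_1$ inequality for balls centered on $F$. Consider now a ball $\bB(z,R)$ with $z\in\Omega$. If $\ell(z)\geq2R$, then $W_i$ is comparable to a constant on it. Otherwise it lies in $\bB(\bar z,3R)$. In both cases the $A_1$ inequality follows.
\end{proof}

Fix such an $N$. Since $W_0$ is comparable to a constant on each ball $\bB(z,\ell(z)/2)$, a smooth partition of unity gives a weight $w_0\asymp W_0$ that is smooth on $\Omega$. Let $Q_t$ and $q$ be the semigroup and the transition density of $Z^{w_0}$. For $x\in F$, $z\in\R^N$ and bounded Borel $f\geq0$ on $F$, define
\[
G(x,z):=\int_0^\infty q(t,x,z)\,dt,\qquad U_f(z):=\int_FG(x,z)f(x)\,m(dx),\qquad U:=U_1.
\]
By the semigroup property,
\begin{equation}\label{e:QU}
Q_tU_f(z)=\int_t^\infty\int_Fq(s,x,z)f(x)\,m(dx)\,ds.
\end{equation}

\begin{lemma}\label{L:green}
\begin{enumerate}[\rm(a)]
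\item For $x\in F$ and $z\neq x$, $G(x,z)$ is continuous and comparable to $1/v_0(x,|x-z|)$.
\item $U(z)\asymp1/\Psi(\bar z,\ell(z))$ on $\Omega$. If $f\geq0$ is bounded and continuous on $F$, then $U_f(z)/U(z)\to f(x)$ as $\Omega\ni z\to x\in F$.
\item $U_f$ is smooth on $\Omega$, and $\dv(w_0\nabla U_f)=0$ there.
\item $F$ has zero capacity for $(\sD_{w_0},\sW_{w_0})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a). By \eqref{e:gauss}, doubling, Lemma \ref{L:A1} and \eqref{e:Psi},
\[
G(x,z)\asymp\int_{|x-z|}^\infty\frac{r\,dr}{w_0(\bB(x,r))}\asymp\int_{|x-z|}^\infty\frac{dr}{r\,v_0(x,r)}\asymp\frac1{v_0(x,|x-z|)}.
\]
Continuity follows from that of $q$ by dominated convergence.

(b). By \eqref{e:Psi} and summation over dyadic annuli,
\begin{equation}\label{e:tail2}
\int_{F\setminus\bB(x,r)}\frac{m(dy)}{v_0(x,|x-y|)}\lesssim\frac1{\Psi(x,r)}\quad\hbox{for }x\in F\hbox{ and }r>0.
\end{equation}
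For $z\in\Omega$ and $y\in F$ we have $|y-z|\asymp\ell(z)+|y-\bar z|$, so $G(y,z)\asymp1/v_0(\bar z,\ell(z)+|y-\bar z|)$. The integral of this over $\bB(\bar z,\ell(z))$ is comparable to $1/\Psi(\bar z,\ell(z))$, and \eqref{e:tail2} bounds the rest. This proves the estimate for $U$. For $|z-x|<r/2$, by (a), \eqref{e:tail2} and \eqref{e:Psi},
\[
\frac1{U(z)}\int_{F\setminus\bB(x,r)}G(y,z)\,m(dy)\lesssim\frac{\Psi(\bar z,\ell(z))}{\Psi(x,r)}\lesssim\Big(\frac{\ell(z)}r\Big)^\gamma.
\]
So the probability measures $U(z)^{-1}G(y,z)m(dy)$ converge weakly to the point mass at $x$ as $z\to x$.

(c). By the bounds just used, $U_f$ is continuous on $\Omega$. Let $\varphi\in C_c^\infty(\Omega)$ and $L_0\varphi:=w_0^{-1}\dv(w_0\nabla\varphi)\in C_c^\infty(\Omega)$. Dynkin's formula $Q_t\varphi-\varphi=\int_0^tQ_sL_0\varphi\,ds$ holds in $L^2$, and hence everywhere, as both sides are continuous. Letting $t\to\infty$ at a point $x\in F$ gives
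\[
\int_\Omega G(x,z)\dv(w_0\nabla\varphi)(z)\,dz=-\varphi(x)=0.
\]
Integrating against $f\,m$ shows that $U_f$ is a distributional solution in $\Omega$. It is smooth because $w_0$ is smooth and positive there.

(d). Let $r\leq1\wedge R$ and let $\{y_l\}$ be as in \eqref{e:sums}. The function $u(z):=1\wedge\max_l(2-|z-y_l|/r)^+$ equals $1$ near $F\cap\bB(x,2R)$, and
\[
\int_{\R^N}(|\nabla u|^2+u^2)w_0\,dz\lesssim r^{-2}\sum_lw_0(\bB(y_l,2r))\lesssim\sum_lv_0(y_l,r).
\]
By \eqref{e:sums}, this tends to $0$ as $r\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{T:trace}}

Define
\[
w:=U^2w_0\quad\hbox{on }\Omega.
\]
By Lemma \ref{L:green}(b) and (c), $w$ is smooth on $\Omega$ and $w\asymp W_1$. So $w$ is an $A_1$ weight, and part (a) follows from Lemmas \ref{L:A1} and \ref{L:green}(a).

\smallskip
\noindent\emph{The killed process.} The map $u\mapsto Uu$ is unitary from $L^2(w\,dz)$ onto $L^2(w_0\,dz)$, and it maps $C_c^\infty(\Omega)$ onto itself. For $u\in C_c^\infty(\Omega)$, Lemma \ref{L:green}(c) gives
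\[
\sD_{w_0}(Uu,Uu)=\int_\Omega|\nabla u|^2U^2w_0\,dz+\int_\Omega\nabla U\cdot\nabla(Uu^2)\,w_0\,dz=\sD_w(u,u).
\]
For either weight, $C_c^\infty(\Omega)$ is a core for the process killed on $F$, see \cite[Theorem 4.4.3]{FOT}. By Lemma \ref{L:green}(d), killing on $F$ does not change the Dirichlet form of $Z^{w_0}$. Hence the killed semigroup of $Z^w$ is the Doob transform
\begin{equation}\label{e:doob}
P_t^\Omega u=U^{-1}Q_t(Uu)\quad\hbox{a.e. on }\Omega.
\end{equation}
By monotone convergence this holds for all Borel $u\geq0$.

\smallskip
\noindent\emph{Proof of} (b). As $Z^w$ is conservative, \eqref{e:doob} gives $\bP_z(\sigma_F>t)=Q_tU(z)/U(z)$ for a.e. $z\in\Omega$. By \eqref{e:QU} and $U(z)<\infty$, this tends to $0$ as $t\to\infty$. Thus $\bP_z(\sigma_F=\infty)=0$ for a.e. $z$. The same then holds for every $z$, by the Markov property at time $1$ and the existence of a transition density.

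Let $f\geq0$ be bounded and continuous on $F$, and put $h:=U_f/U$. Then $h$ is bounded and smooth on $\Omega$, and
\[
\dv(w\nabla h)=U\dv(w_0\nabla U_f)-U_f\dv(w_0\nabla U)=0.
\]
Exhaust $\Omega$ by relatively compact open sets, with exit times $T_j$. Dynkin's formula gives $h(z)=\bE_z[h(Z^w_{T_j})]$ for large $j$. Since $T_j\uparrow\sigma_F<\infty$ and the paths are continuous, Lemma \ref{L:green}(b) and bounded convergence give $h(z)=\bE_z[f(Z^w_{\sigma_F})]$. Therefore
\begin{equation}\label{e:hit}
\bP_z(Z^w_{\sigma_F}\in dx)=U(z)^{-1}G(x,z)\,m(dx)\quad\hbox{for }z\in\Omega.
\end{equation}

\smallskip
\noindent\emph{Proof of} (c). By (b), Proposition \ref{P:feller} applies. A Borel set of zero capacity is a.s. not hit from a.e. starting point, so it is $m$-null by \eqref{e:hit}. If $u\in\sW_w$ vanishes $m$-a.e., then $Hu=0$ on $\Omega$ by \eqref{e:hit}. Since $Hu$ is quasi-continuous and $F$ is Lebesgue null, $Hu=0$ q.e. on $\R^N$. As $Hu=u$ q.e. on $F$, we conclude that $m$ is admissible.

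It remains to compute the Feller measure. Let $f,g\geq0$ be bounded Borel functions on $F$. By \eqref{e:hit}, \eqref{e:doob}, \eqref{e:QU} and Fubini's theorem,
\begin{align*}
\frac1t\int_\Omega(Hf-P_t^\Omega Hf)\,Hg\,w\,dz&=\frac1t\int_\Omega(U_f-Q_tU_f)\,U_g\,w_0\,dz\\
&=\frac1t\int_0^t\int_Ff(x)\,Q_sU_g(x)\,m(dx)\,ds.
\end{align*}
By \eqref{e:QU}, $Q_sU_g\uparrow U_g$ everywhere as $s\downarrow0$. So the limit in \eqref{e:feller} is
\[
\int_FfU_g\,dm=\iint f(x)g(y)G(x,y)\,m(dx)m(dy).
\]
Thus $\Theta(dx,dy)=G(x,y)m(dx)m(dy)$ off the diagonal, and (c) follows from \eqref{e:trace} and Proposition \ref{P:feller}. \qed

\section{Heat kernel estimates}\label{S:5}

We now combine the two constructions and relate them to ${\bf HK}(\phi)$.

\begin{proof}[Proof of Theorem \ref{mainthm}]
Proposition \ref{P:euc} shows that ${\rm Cap}(\phi)_\leq$ implies ${\rm Euc}(\phi)$.

Assume ${\rm Euc}(\phi)$, and identify $\sX$ with its closed image $F\subset\R^n$. By Proposition \ref{P:core} with $\theta=1$, $(\sE,\sF)$ is regular with core $\Lip_c(F)$. By \eqref{e:euc}, $\mu$ has full support and is doubling for $d$. By \eqref{e:balls}, both $m$ and $\mu$ are doubling for the Euclidean metric, and in the notation of Section \ref{S:4},
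\begin{equation}\label{e:dict}
m(\bB(x,\rho(x,r)))\asymp V(x,r),\qquad\Psi(x,\rho(x,r))\asymp\phi(r).
\end{equation}
By \eqref{e:gauge} and \eqref{e:phi}, condition \eqref{e:Psi} holds with $\gamma=\beta_1/\gamma_2$. Let $w$ and $G$ be given by Theorem \ref{T:trace}. Part (a) of that theorem and \eqref{e:dict} give \eqref{e:wvol}. Since $|x-y|\asymp\rho(x,d(x,y))$, they also give
\[
G(x,y)\asymp\frac1{V(x,d(x,y))\phi(d(x,y))}\asymp J(x,y)\quad\hbox{for distinct }x,y\in\sX.
\]
By Theorem \ref{T:trace}(c), the closed forms $\check\sE$ and $\sE$ on $L^2(\sX;m)$ are comparable on their common core $\Lip_c(F)$. Hence $\check\sF=\sF$, and ${\rm Tr}(\phi)$ holds with $\check J=G$.

To prove \eqref{e:classical}, apply Theorem \ref{T:trace} a second time, with $\mu$ in place of $m$, so that $\Psi(x,r)=r^\alpha$. Take $N$ large enough for both applications. The function $W_1$ depends only on $F$, $\mu$, $\alpha$ and $N$, so the new weight $w'$ is comparable to $w$. Comparable weights have the same extended Dirichlet space and the same sets of zero capacity. By \eqref{e:trace}, the two trace forms are therefore comparable on $\Lip_c(F)$. The first is comparable to $\sE$, and the second to the right side of \eqref{e:classical}.

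Next assume ${\rm Tr}(\phi)$. The function $\eta=\eta_{x,r}$ of \eqref{e:lipcut}, defined on $\R^N$, is supported in $\bB(x,C\rho(x,r))$ and satisfies $|\nabla\eta|\lesssim1/\rho(x,r)$. By \eqref{e:trace}, the doubling property of $w$ and \eqref{e:wvol},
\[
\sE(\eta|_\sX,\eta|_\sX)\asymp\check\sE(\eta|_\sX,\eta|_\sX)\leq\sD_w(\eta,\eta)\lesssim V(x,r)/\phi(r).
\]
So ${\rm Cap}(\phi)_\leq$ holds, and the three conditions are equivalent. As they imply regularity, the last assertion of the theorem follows from \eqref{e:known}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:open}]
(a). By \eqref{e:known} and Theorem \ref{mainthm}, ${\rm Euc}(\phi)$ holds. Take $\theta>1$ in the range of Proposition \ref{P:core}, and consider the symmetric kernel
\[
\big(V(x,r)+V(y,r)\big)^{-1}\phi(r)^{-\theta},\qquad r=d(x,y).
\]
It satisfies ${\bf J}_{\phi^\theta}$. By Proposition \ref{P:core} and \eqref{e:known}, its form has a heat kernel $\tilde p$ satisfying ${\bf HK}(\phi^\theta)$. The subordinate process has jump kernel $c_\theta\int_0^\infty\tilde p(t,x,y)t^{-1-1/\theta}dt$. The integral over $t\leq\phi(r)^\theta$ is comparable to $1/(V(x,r)\phi(r))$, and the remaining integral is bounded by a multiple of the same quantity. So this kernel is comparable to $J$.

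(b). Suppose that $\beta$ belongs to the set. The argument for (a) applies to every $\theta$ in the range of Proposition \ref{P:core}, and shows that the set contains $(0,\beta')$ for some $\beta'>\beta$. For $\beta<2$, the $d$-Lipschitz cut-off functions give ${\rm Cap}(r^\beta)_\leq$ for any kernel satisfying ${\bf J}_{r^\beta}$. By Theorem \ref{mainthm}, the set thus contains $(0,2)$. It is therefore of the form $(0,\beta_*)$ with $\beta_*\geq2$.
\end{proof}

\end{document}
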